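\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\prt}{par}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Eigenfunctions and expansion maps]{Eigenfunctions and expansion maps for substitution tiling systems}
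\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that measurable eigenfunctions of a primitive substitution tiling system in $\R^d$ are continuous, without assuming finite local complexity, recognizability, or algebraicity of the expansion. For tilings of finite local complexity we determine, for an arbitrary expansion map, whether all, some, or none of the tilings with that expansion are weak-mixing. As part of the proof we show that every Perron linear map is the expansion of a self-affine tiling, as conjectured by Kenyon and Solomyak.
\end{abstract}

\maketitle

\section{Introduction}

A tile-substitution inflates each of finitely many prototiles by an expanding linear map $\phi$ and cuts the result into translates of the prototiles. If the substitution is primitive, translation of the resulting tilings is a uniquely ergodic $\R^d$-action. This paper is about the eigenfunctions of that action.

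Solomyak \cite{Sol07} proved two theorems on them, both under the hypothesis of finite local complexity (FLC). His main theorem is that measurable eigenfunctions are continuous. The second says that when $\phi$ is the dilation by $\theta$, non-constant eigenfunctions exist exactly when $\theta$ is a Pisot number. He pointed out that no analogue was available for a general $\phi$. We strengthen both theorems.

First, we remove FLC from the continuity theorem and put nothing in its place (Theorem~\ref{th-main}). The best earlier result without FLC, by Lee and Solomyak \cite{LS19}, requires the substitution to be recognizable and the eigenvalues of $\phi$ to be algebraic integers.

Second, we find the Pisot criterion for an arbitrary expansion of an FLC tiling (Theorem~\ref{th-Pisot}). In general $\phi$ does not decide whether the system is weak-mixing. We give algebraic conditions that are necessary and sufficient for all tilings with expansion $\phi$ to be weak-mixing, and for none of them to be. We do the same for the property of having a relatively dense set of eigenvalues (Theorem~\ref{th-Meyer}).

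To prove that these conditions are sharp we have to construct tilings with a prescribed expansion. The construction completes the characterization of the expansion maps of self-affine tilings (Theorem~\ref{th-exist}), a problem which goes back to Thurston \cite{Thur}.

\section{Historical Remarks}

Continuity of eigenfunctions was proved for symbolic substitutions by B. Host \cite{Host} and for FLC tile-substitutions by B. Solomyak \cite{Sol97,Sol07}. These proofs depend on recovering the supertiles from the tiling, at least up to periods. Primitive tile-substitutions without FLC were exhibited in \cite{Ken92,FR}, among other places, and their ergodic theory was developed by N. P. Frank and L. Sadun \cite{FS} and by J.-Y. Lee and Solomyak \cite{LS19}. The conditional continuity theorem mentioned above is in \cite[Sec.\,5]{LS19}.

The Pisot criterion was established in \cite{Sol97} for self-similar tilings of the line and the plane, and in \cite{Sol07} for dilations. The necessity of a Pisot family condition holds more generally \cite{Robi,LS19}, and has a quantitative form \cite{MM}. Sufficiency needs a rigidity theorem for the return vectors. Lee and Solomyak \cite{LS12} obtained one when $\phi$ is diagonalizable and its eigenvalues are algebraic conjugates of equal multiplicity. In \cite{LS19} rigidity is taken as a hypothesis.

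The expansion constants of self-affine tilings of the line are, up to sign, the Perron numbers, by a theorem of D. Lind \cite{Lind}. W. Thurston \cite{Thur} showed that the expansion of a self-similar tiling of the plane is a complex Perron number. His necessary condition was extended to diagonalizable maps by R. Kenyon and Solomyak \cite{KS}, and to all maps by J. Kwapisz \cite{Kw}. For the converse, Kenyon \cite{Ken96} gave a construction in the plane. According to \cite{KS}, that proof is incomplete, although a version of it realizes high powers of the given number. Sufficiency in all dimensions is conjectured in \cite{KS}. The survey \cite{Sol18} records it as a conjecture even when $\phi$ may be replaced by a power.

We borrow several ideas. The martingale in Section~\ref{sec-cont} comes from work on linearly recurrent Cantor systems \cite{CDHM,BDM}. Section~\ref{sec-rigid} follows the scheme of \cite{Thur,KS} and uses Kwapisz's idea of averaging the address map. Building a tiling in a lattice of higher dimension, as we do in Section~\ref{sec-constr}, is the approach of \cite{Ken96}. Passing from a local rule to an exact substitution is in the spirit of \cite{LW,LMS,Sol05}. Our shears are shape deformations in the sense of A. Clark and Sadun \cite{CS}.

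\section{Preliminaries and Statement of Results}

Our terminology is that of \cite{Sol07}. We write $\ee(t)=e^{2\pi it}$, $|A|$ for the Lebesgue measure of a set $A$, and $B_R(x)$ for a closed ball, with $B_R=B_R(0)$.

\subsection{Tile-substitutions.}
A {\em tile} is a compact subset of $\R^d$, equal to the closure of its interior, together with a label called its {\em type}. Tiles need not be connected, and we often identify a tile with its support. A {\em patch} is a finite set of tiles with disjoint interiors. A {\em tiling} is a set of tiles with disjoint interiors which covers $\R^d$.

Let $\phi$ be an expanding linear map, that is, one with all eigenvalues of modulus greater than $1$. Fix prototiles $T_j=(A_j,j)$, $j\le m$. A {\em tile-substitution} $\om$ with expansion $\phi$ assigns to $T_j$ a patch $\om(T_j)$ of translated prototiles whose union is $\phi A_j$. The rule $\om(T_j+x)=\om(T_j)+\phi x$ extends it to patches and tilings. Let ${\sf S}_{ij}$ count the tiles of type $i$ in $\om(T_j)$. We call $\om$ {\em primitive} if a power of ${\sf S}$ is positive.

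A patch is {\em legal} if it has a translate inside some $\om^n(T_j)$. The set of {\em return vectors} is
$$
\Xi=\{z\in\R^d:\ \{T,T+z\}\ \mbox{is legal for some tile}\ T\}.
$$
For primitive $\om$ it spans $\R^d$, and $\phi\Xi\subset\Xi$.

A tiling has {\em FLC} if, for each $R$, it has finitely many patches of diameter at most $R$ up to translation. It is {\em repetitive} if the translates of each of its patches occur in it relatively densely. A {\em self-affine tiling} is a repetitive FLC tiling fixed by a primitive tile-substitution. All its patches are legal.

\subsection{Tiling dynamical systems.}
Tilings $\Sk_k$ converge to $\Sk$ if, for each $j$, the counting measures of the sets $\{x:\ T_j+x\in\Sk_k\}$ converge vaguely to the corresponding measure for $\Sk$. This is the local rubber topology used in \cite{LS19}. The {\em tiling space} $X_\om$ is the closure of the set of tilings all of whose patches are legal. It is compact and metrizable, and under FLC it is the space considered in \cite{Sol07}.

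For primitive $\om$ the action $\Sk\mapsto\Sk-g$ has a unique invariant probability measure $\mu$; see \cite{FS,LS19} or Lemma~\ref{lem-ue}. A vector $\alpha\in\R^d$ is an {\em eigenvalue} if there is a non-zero $f\in L^2(\mu)$, an {\em eigenfunction}, such that for every $g\in\R^d$,
$$
f(\Sk-g)=\ee(\langle g,\alpha\rangle)f(\Sk)\quad\mbox{for $\mu$-a.e.}\ \Sk.
$$
The eigenvalues form a group. The system (or the tiling) is {\em weak-mixing} if this group is trivial.

\begin{theorem}\label{th-main}
Let $\om$ be a primitive tile-substitution with expansion $\phi$. Finite local complexity is not assumed.

{\bf (i)} Each measurable eigenfunction of $(X_\om,\R^d,\mu)$ is equal almost everywhere to a continuous one.

{\bf (ii)} If $\alpha$ is an eigenvalue, then
\begin{equation}\label{eq-sum}
\sum_{n\ge0}\dist(\langle\phi^nz,\alpha\rangle,\Z)^2<\infty\quad\mbox{for all}\ z\in\Xi.
\end{equation}
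Conversely, if (\ref{eq-sum}) holds, then $(\phi^T)^k\alpha$ is an eigenvalue for all large $k$.
\end{theorem}

\subsection{Expansion maps.}
Conjugates of algebraic numbers are Galois conjugates over $\Q$, and a number counts as its own conjugate.

\begin{defi}
An expanding map $\phi$ is {\em Perron} if its eigenvalues are algebraic integers and the following holds. If $\lam$ is an eigenvalue and $\gam$ is a conjugate of $\lam$ with $|\gam|\ge|\lam|$, then for every $s$ the map $\phi$ has at least as many Jordan blocks of size $s$ at $\gam$ as at $\lam$.
\end{defi}

\begin{theorem}\label{th-exist}
An expanding linear map is the expansion of a self-affine tiling if and only if it is Perron.
\end{theorem}

The new assertion is sufficiency. Necessity is due to \cite{KS,Kw}; in the form stated here it also falls out of Section~\ref{sec-rigid}.

\subsection{Existence of eigenvalues.}
Suppose that the eigenvalues of $\phi$ are algebraic. Let $\tau(\phi)$ be the least $r$ such that every eigenvalue $\gam$ has a conjugate of modulus at most $r$ whose algebraic multiplicity in $\phi$ is at least that of $\gam$.

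\begin{defi}\label{def-stable}
The minimal polynomial $p$ of an algebraic integer eigenvalue of $\phi$ is called {\em $\phi$-Pisot} if all its roots of modulus at least $1$ are eigenvalues of $\phi$. Let $s(p)$ be the largest size of a Jordan block of $\phi$ at a root of $p$. A {\em stable} polynomial is a $\phi$-Pisot polynomial $p$ such that
\begin{itemize}
\item[(a)] some root of $p$ has modulus at least $\tau(\phi)$;
\item[(b)] $\phi$ has the same number of Jordan blocks of size $s(p)$ at all the roots of $p$ outside the unit circle.
\end{itemize}
\end{defi}

\begin{theorem}\label{th-Pisot}
Let $\phi$ be a Perron map.

{\bf (i)} Every self-affine tiling with expansion $\phi$ is weak-mixing if and only if there is no $\phi$-Pisot polynomial.

{\bf (ii)} No self-affine tiling with expansion $\phi$ is weak-mixing if and only if there is a stable polynomial.
\end{theorem}

Say that $\phi$ is of {\em Pisot type} if the minimal polynomial of each eigenvalue is $\phi$-Pisot, and conjugate eigenvalues have the same number of Jordan blocks of each size.

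\begin{theorem}\label{th-Meyer}
Let $\phi$ be a Perron map.

{\bf (i)} Some self-affine tiling with expansion $\phi$ has a relatively dense set of eigenvalues if and only if $\phi$ is of Pisot type.

{\bf (ii)} All of them do if and only if $\phi$ is of Pisot type and each of its eigenvalues has a conjugate of modulus at least $\tau(\phi)$.
\end{theorem}

{\bf Remarks.}
1. If $\phi$ is a Perron similitude, or satisfies the hypotheses of \cite{LS12}, then every $\phi$-Pisot polynomial is stable. So the criteria of \cite{Sol07,LS12} are special cases, and weak-mixing of a self-similar tiling is decided by its expansion in every dimension.

2. Let $\phi=\diag(2,\theta)$, where $\theta$ is a Perron number but not a Pisot number. Then $\tau(\phi)=\max\{2,\theta\}$. If $\theta<2$, no tiling with this expansion is weak-mixing. If $\theta>2$, some are and some are not.

3. Let $\lam_1\approx2.199$ and $\lam_2\approx-1.912$ be the roots of $t^3-t^2-4t+3$ outside the unit circle. The map $\diag(\lam_1,\lam_2,\lam_1)$ is considered in \cite{LS12}. Its whole spectrum is a Pisot family. Nevertheless (b) fails, so it is the expansion of a weak-mixing tiling.

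4. The eigenvalues of a self-affine tiling are relatively dense exactly when its control points form a Meyer set \cite{LS08} (see also \cite{LS12}). Thus Theorem~\ref{th-Meyer} also describes the Meyer property. For example, $\diag(2,3)$ is the expansion of a non-Meyer self-affine tiling.

5. The tiles that we construct are tiles in the sense of \cite{Sol07,KS}. We do not claim that they are connected.

\section{Continuous eigenfunctions}\label{sec-cont}

Here we prove Theorem~\ref{th-main}. We build the eigenfunction on an extension of $X_\om$ in which the supertiles are part of the data, and then use unique ergodicity to bring it down.

Passing to a power of $\om$ affects neither $X_\om$, nor $\Xi$, nor condition (\ref{eq-sum}). Also, if $f$ is a continuous eigenfunction for $\alpha$, then $f\circ\om$ is one for $\phi^T\alpha$. So it is enough to treat a power of $\om$. Taking one and translating the prototiles, we arrange that
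\begin{equation}\label{eq-norm}
T_1\in\om(T_j)\ \ \mbox{for all}\ j,\qquad A_1\subset\Int\phi A_1.
\end{equation}
Then $\Tk=\bigcup_n\om^n(T_1)$ is a tiling fixed by $\om$, and $X_\om$ is its orbit closure.

Tile boundaries have measure zero. This is known \cite{Prag}, and FLC plays no role in it. Indeed, comparing volumes of interiors shows that ${\sf S}$ has spectral radius at most $|\det\phi|$. Let ${\sf S}'$ count only the tiles of $\om(T_j)$ which meet $\partial(\phi A_j)$. Its spectral radius is strictly smaller, while $|\det\phi|\,|\partial A_j|\le\sum_i{\sf S}'_{ij}|\partial A_i|$. Hence $|\partial A_j|=0$, and $|\det\phi|$ is the Perron--Frobenius eigenvalue of ${\sf S}$.

Consider the compact space
$$
\wt X=\{(\Sk_n)_{n\ge0}:\ \Sk_n\in X_\om,\ \om(\Sk_{n+1})=\Sk_n\},
$$
on which $g\in\R^d$ acts by $(\Sk_n)\mapsto(\Sk_n-\phi^{-n}g)$. The projection to $\Sk_0$ is a factor map onto $X_\om$, since its image is closed, invariant, and contains $\Tk$. Write the tile of $\Sk_n$ containing the origin as $T_{j_n}-\phi^{-n}x_n$, with $x_n\in\phi^nA_{j_n}$. Let $\Fk_n$ be the $\sigma$-algebra generated by $(j_n,x_n)$.

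\begin{lemma}\label{lem-ue}
The action on $\wt X$ has a unique invariant probability measure $\wt\mu$. Modulo null sets, the $\Fk_n$ increase to the Borel $\sigma$-algebra. There are constants $q(j)>0$ such that $(j_n,x_n)$ has density $|\det\phi|^{-n}q(j)$ on $\{j\}\times\phi^nA_j$.
\end{lemma}

{\em Proof.}
Take any invariant probability measure. The random set $\{x:\ T_j-\phi^{-n}x\in\Sk_n\}$ is stationary, so its intensity is a constant $q_n(j)$ times Lebesgue measure. Since boundaries are null, $(j_n,x_n)$ is well defined almost surely, and has density $q_n(j)$ on $\{j\}\times\phi^nA_j$. Subdivision gives $\Fk_n\subset\Fk_{n+1}$ and $q_n={\sf S}q_{n+1}$. Thus $q_n$ belongs to $\bigcap_k{\sf S}^k\R_+^m$, which is the Perron--Frobenius ray. Together with $\sum_jq_n(j)|\phi^nA_j|=1$, this determines $q_n$ and gives the stated form.

For fixed $R$, the proportion of points $x\in\phi^nA_j$ with $B_R(x)\not\subset\phi^nA_j$ tends to zero, because $|\partial A_j|=0$. So the increasing sets $\phi^nA_{j_n}-x_n$ almost surely exhaust $\R^d$. When they do, the sequence $(j_n,x_n)$ determines all the $\Sk_k$. Hence the $\Fk_n$ generate, and the measure is unique. \qed

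\medskip

Invariant measures on $X_\om$ lift to $\wt X$, so $\mu$ is unique and is the image of $\wt\mu$.

\begin{lemma}\label{lem-mart}
Every eigenvalue $\alpha$ satisfies (\ref{eq-sum}).
\end{lemma}

{\em Proof.}
Lift the eigenfunction $f$ to $\wt X$. By ergodicity we may assume $|f|=1$. The complex measure
$$
B\mapsto\int f\cdot\#\{x\in B:\ T_j-\phi^{-n}x\in\Sk_n\}\,d\wt\mu
$$
is multiplied by $\ee(\langle g,\alpha\rangle)$ when $B$ is translated by $g$. Hence it is a multiple of $\ee(\langle x,\alpha\rangle)\,dx$, and
$$
f_n:={\mathbb E}(f\,|\,\Fk_n)=c_n(j_n)\,\ee(\langle x_n,\alpha\rangle)
$$
for some constants $c_n(j)$. Since $f_n\to f$ in $L^2$ and $\wt\mu(j_n=j)=q(j)|A_j|>0$, we have $|c_n(j)|\to1$.

Let $z\in\Xi$, say $T_i+u,\ T_i+u+z\in\om^k(T_j)$, and let $v$ be $u$ or $u+z$. The event $\{j_{n+k}=j,\ x_{n+k}\in\phi^n(A_i+v)\}$ has a positive probability independent of $n$. On it, $j_n=i$ and $x_n=x_{n+k}-\phi^nv$. Orthogonality of martingale differences gives $\sum_n\|f_{n+k}-f_n\|_2^2\le k$, so
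$$
\sum_n\bigl|c_{n+k}(j)\,\ee(\langle\phi^nv,\alpha\rangle)-c_n(i)\bigr|^2<\infty.
$$
Subtracting the sequences for the two values of $v$, we find that $\ee(\langle\phi^nz,\alpha\rangle)-1$ is square-summable. \qed

\medskip

The next lemma is Pisot's classical argument; see \cite[Ch.\,I]{Salem} for it and for the lemmas of Kronecker and Fatou. Square-summability is what makes an algebraicity hypothesis unnecessary.

\begin{lemma}\label{lem-Pisot}
Let $\langle\phi^nz,\alpha\rangle=k_n+\eps_n$, where $k_n\in\Z$ and $\sum\eps_n^2<\infty$. Then $\eps_n\to0$ exponentially. If $\langle z,\alpha\rangle\ne0$, then there is a $\phi$-Pisot polynomial.
\end{lemma}

{\em Proof.}
Let $t^d+a_1t^{d-1}+\dots+a_d$ be the characteristic polynomial of $\phi$. By the Cayley--Hamilton theorem, $\eta_n=k_n+a_1k_{n-1}+\dots+a_dk_{n-d}$ is square-summable. In the determinant $\det(k_{i+j})_{0\le i,j\le n}$, column operations replace the $j$-th column by $(\eta_{i+j})_i$ for all $j\ge d$. The norm of this column tends to zero as $j\to\infty$, uniformly in $n$. The first $d$ columns grow at most exponentially in $n$. By Hadamard's inequality the determinants tend to zero, and being integers, they eventually vanish. By Kronecker's lemma, $\sum k_nt^n$ is rational.

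Therefore $\sum\eps_nt^n$ is rational too. Its coefficients tend to zero, so it has no pole in the closed unit disk. This is the first claim. In that disk, $\sum k_nt^n$ thus has the same poles as $\langle(I-t\phi)^{-1}z,\alpha\rangle$. They are reciprocals of eigenvalues of $\phi$, and there is at least one if $\langle z,\alpha\rangle\ne0$. By Fatou's lemma, the reciprocals of all the poles of $\sum k_nt^n$ form a set of algebraic integers closed under conjugation. This gives the second claim. \qed

\begin{lemma}\label{lem-h}
Suppose that (\ref{eq-sum}) holds. Then $\wt X$ carries a continuous eigenfunction $h$ of modulus $1$ with eigenvalue $\alpha$, and there are $C$ and $\rho<1$ such that
\begin{equation}\label{eq-h}
\bigl|h((\Sk_k)_k)-\ee(-\langle\phi^nx,\alpha\rangle)\bigr|\le C\rho^n\quad\mbox{whenever}\ T_i+x\in\Sk_n.
\end{equation}
\end{lemma}

{\em Proof.}
Call $u$ a digit if $T_i+u\in\om(T_j)$ for some $i,j$. By (\ref{eq-norm}), $\om^2(T_j)$ then contains $T_1$ and $T_1+\phi u$, so $\phi u\in\Xi$. There are finitely many digits, so Lemma~\ref{lem-Pisot} gives $\rho<1$ with $\dist(\langle\phi^nu,\alpha\rangle,\Z)=O(\rho^n)$ for all of them.

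If $T_i+x\in\Tk$, then $x$ is a finite sum $\sum_k\phi^ku_k$ with digits $u_k$. Summing a geometric series, we obtain
\begin{equation}\label{eq-unif}
\dist(\langle\phi^n(x-x'),\alpha\rangle,\Z)\le C'\rho^n
\end{equation}
for any two tiles $T_i+x$ and $T_{i'}+x'$ of $\Tk$. This property survives translations and limits, so it holds in every tiling of $X_\om$.

Choose any tile $T_i+x\in\Sk_n$ and put $h_n=\ee(-\langle\phi^nx,\alpha\rangle)$. By (\ref{eq-unif}), another choice changes $h_n$ by $O(\rho^n)$. If $T_i+x\in\Sk_{n+1}$, then $T_1+\phi x\in\Sk_n$, so $h_{n+1}-h_n=O(\rho^n)$. Thus $h=\lim h_n$ exists, does not depend on the choices, and satisfies (\ref{eq-h}). The eigenvalue equation and continuity both follow from (\ref{eq-h}). \qed

\medskip

{\em Conclusion of the proof of Theorem~\ref{th-main}.}
Let $f$ be a measurable eigenfunction with eigenvalue $\alpha$. Lemmas \ref{lem-mart} and \ref{lem-h} provide $h$. By ergodicity, after multiplying $f$ by a constant, $h((\Sk_n))=f(\Sk_0)$ for $\wt\mu$-a.e.\ point.

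Let $\xi,\xi'\in\wt X$ have the same image in $X_\om$. Choose an invariant probability measure on the orbit closure of $(\xi,\xi')$ in $\wt X\times\wt X$. On this orbit closure the two coordinates have the same image in $X_\om$, and the function $h\otimes\overline h$ is constant. Both marginals equal $\wt\mu$ by Lemma~\ref{lem-ue}, so $h\otimes\overline h=|f|^2=1$ almost everywhere. Hence $h(\xi)=h(\xi')$. Thus $h$ is constant on the fibers of a continuous surjection of compact metric spaces, and descends to a continuous function on $X_\om$. This proves (i).

It remains to prove the converse in (ii). Assume (\ref{eq-sum}) and let $h$ be as in Lemma~\ref{lem-h}. The function $(\Sk_n)\mapsto h((\om^k\Sk_n)_n)$ is an eigenfunction on $\wt X$ for $(\phi^T)^k\alpha$. By (\ref{eq-h}) with $n=k$, it is within $C\rho^k$ of a Borel function of $\Sk_0$ of modulus $1$. For large $k$ its conditional expectation given $\Sk_0$ is therefore non-zero, and this is the required eigenfunction on $X_\om$. \qed

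\section{Rigidity}\label{sec-rigid}

In this section $\Tk$ is a self-affine tiling of $E=\R^d$ with expansion $\phi$. We take the prototiles to be tiles of $\Tk$, and use a Euclidean norm in which $\beta=\|\phi^{-1}\|<1$. By $[A]$ we denote the patch of $\Tk$-tiles which meet $A$.

By FLC the group generated by $\Xi$ is finitely generated. Let $a$ be an isomorphism from it onto $\Z^\ell$, the {\em address map}, and put $W=\R^\ell$. There are a linear surjection $V:W\to E$ and a non-singular integer matrix $M$ such that
\begin{equation}\label{eq-VM}
Va(z)=z,\qquad a(\phi z)=Ma(z),\qquad VM=\phi V.
\end{equation}
In particular, the eigenvalues of $\phi$ are algebraic integers. Put $K=\ker V$. It contains no non-zero rational vector. If a subspace $U$ is invariant under $M$ or $\phi$, then $U_\gam$ denotes the generalized $\gam$-eigenspace in $U\otimes\C$.

\begin{theorem}\label{th-rigid}
The map $\phi$ is Perron, and all eigenvalues of $M|_K$ have modulus less than $\tau(\phi)$.
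\end{theorem}

We start with a rate of convergence for averages. It takes the place of the differentiation argument in \cite{KS}, and is fast enough to absorb the polynomial factors coming from Jordan blocks. Call a bounded measurable function $u$ on $E$ {\em local} if, for some $R$, we have $u(x+z)=u(x)$ whenever $[B_R(x)]+z\subset\Tk$.

\begin{lemma}\label{lem-avg}
If $u$ is local, there are $\overline u$ and $\kappa<1$ such that, for each ball $B$, the average of $u$ over $\phi^nB+y$ is $\overline u+O(\kappa^n)$, uniformly in $y$.
\end{lemma}

{\em Proof.}
For $T\in\Tk$ let $u_n(T)$ be the average of $u$ over $\phi^nT$. It depends only on the translation class of the pair $(T,[T+B_R])$. Fix one such class. By repetitivity there is $k$ such that every $\om^k(T)$ contains a tile of this class. Now $u_{n+k}(T)$ is a convex combination of the $u_n(T')$ with $T'\in\om^k(T)$, in which the fixed class has weight at least some $c>0$. So the convex hulls of the ranges of $u_n$ are nested, and their diameters shrink by the factor $1-c$ every $k$ steps. Thus $u_n$ converges to a constant $\overline u$, uniformly and exponentially.

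Cover $\phi^nB+y$ by the sets $\phi^jT$, where $j=\lfloor n/2\rfloor$. The ellipsoid $\phi^{n-j}B$ has inradius at least a constant times $\beta^{j-n}$. Hence the sets $\phi^jT$ which are only partly contained in $\phi^nB+y$ account for a proportion $O(\beta^{n-j})$ of its volume. \qed

\medskip

Fix $r>1$. Let $\Pi:W\to W$ be the spectral projection of $M$ for the eigenvalues of modulus at least $r$. Then $\|M^{-n}\Pi\|=O(n^\ell r^{-n})$.

Define $b(x)=\Pi a(z)$ for $x$ in the interior of the tile $T_i+z\in\Tk$. Let $G$ be the convolution of $b$ with a smooth probability density supported in $B_1$. By FLC, $G-b$ and the derivative $DG$ are bounded. Moreover,
\begin{equation}\label{eq-G}
G(x+z)=G(x)+\Pi a(z)\quad\mbox{whenever}\ [B_1(x)]+z\subset\Tk,
\end{equation}
so $DG$ is local. Let $H=\overline{DG}$, a linear map from $E$ to $\Pi W$.

Outside a null set, $b\circ\phi-Mb$ takes finitely many values. So $G\circ\phi-MG$ is bounded, and averaging its derivative over $\phi^nB$ gives
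\begin{equation}\label{eq-H}
H\phi=MH.
\end{equation}
It also follows that $M^{-n}G\circ\phi^n$ converges uniformly to a continuous function $F$, with $F-G$ bounded, $F\circ\phi=MF$ and $F(0)=0$. Applying (\ref{eq-G}) to $\phi^nx$ and $\phi^nz$ for $x\in\Int T$, we get
\begin{equation}\label{eq-F}
F(x+z)=F(x)+\Pi a(z)\quad\mbox{if}\ x\in T\ \mbox{and}\ T,\,T+z\in\Tk.
\end{equation}
Let
$$
N=\{v\in E:\ F(x+v)-F(x)\ \mbox{does not depend on}\ x\}.
$$

\begin{lemma}\label{lem-N}
The set $N$ is a $\phi$-invariant subspace, $F=H$ on $N$, and $N_\lam=E_\lam$ whenever $|\lam|\le r$.
\end{lemma}

{\em Proof.}
Clearly $N$ is a closed subgroup and $\phi N=N$. The quotient of $N$ by its identity component is discrete and invariant under a linear contraction, hence trivial. So $N$ is a subspace. On it $F$ is additive and continuous, hence linear. For $v\in N$, the quantity $G(x+tv)-G(x)-tF(v)$ is bounded in $x$ and $t$. Its mean in $x$ is $t(Hv-F(v))$, so $F(v)=Hv$.

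Now let $v$ lie in the real invariant subspace for the eigenvalues of modulus at most $r$, so that $|\phi^nv|=O(n^dr^n)$. We have
$$
F(x+v)-F(x)=M^{-n}\Pi\Bigl(\int_0^1DG(\phi^nx+t\phi^nv)\,\phi^nv\,dt+O(1)\Bigr).
$$
By Lemma~\ref{lem-avg} and (\ref{eq-H}), the average of the right-hand side over $x$ in any ball is
$$
Hv+O(n^{\ell+d}\kappa^n)+O(n^\ell r^{-n}).
$$
Letting $n\to\infty$, we see that $F(x+v)-F(x)=Hv$ for all $x$. \qed

\begin{lemma}\label{lem-span}
The subspace $N$ is spanned by $\Xi\cap N$.
\end{lemma}

{\em Proof.}
We first claim that $\dist(z,N)$ is bounded away from zero for $z\in\Xi\setminus N$. Suppose not, and let $R>2$ and $P=[B_{R+1}]$. Choose $j$ such that every $\om^j(T)$ contains a translate of $P$. Then choose $z\in\Xi$ such that $\phi^jz=v+y$, with $v\in N$, $y\perp N$ and $0<|y|<1$. For some $t$, both $P+t$ and $P+t+\phi^jz$ are $\Tk$-patches. For $x\in B_R$, (\ref{eq-F}) gives
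$$
F(x+y)=F(x+t+\phi^jz)-F(v)-\Pi a(t)=F(x)+\Pi a(\phi^jz)-F(v).
$$
Let $w_R$ be an integer multiple of $y$ with $1\le|w_R|\le2$. Then $F(x+w_R)-F(x)$ is constant on $B_{R-2}$. A limit point of $w_R$, as $R\to\infty$, is a non-zero vector in $N\cap N^\perp$. This contradiction proves the claim.

Given $v\in N$, choose $z_j=jv+O(1)$ with $T_1+z_j\in\Tk$. The projections of the $z_j$ to $N^\perp$ are bounded, and $z_j-z_i\in\Xi$. By the claim these projections take finitely many values. So for some $i$ and infinitely many $j$ we have $z_j-z_i\in\Xi\cap N$, and $(z_j-z_i)/j\to v$. \qed

\medskip

{\em Conclusion of the proof of Theorem~\ref{th-rigid}.}
Let $U\subset W$ be the span of $a(\Xi\cap N)$. It is a rational $M$-invariant subspace, and $VU=N$. By (\ref{eq-F}) and Lemma~\ref{lem-N}, $\Pi=HV$ on $U$. Therefore
\begin{equation}\label{eq-iso}
V:U_\gam\to N_\gam\ \mbox{is an isomorphism with inverse}\ H\quad\mbox{if}\ |\gam|\ge r.
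\end{equation}
If $\lam$ and $\gam$ are conjugate, take a field automorphism of $\C$ sending $\lam$ to $\gam$. Acting on coordinates, it commutes with $M$ and maps $W_\lam$ onto $W_\gam$ and $U_\lam$ onto $U_\gam$, preserving the sizes of Jordan blocks.

Let $\lam$ be an eigenvalue of $\phi$, let $\gam$ be a conjugate with $|\gam|\ge|\lam|$, and take $r=|\lam|$. Then $N_\lam=E_\lam$. By (\ref{eq-iso}), the spaces $E_\lam$, $U_\lam$, $U_\gam$ and $N_\gam$ all have the same block sizes, and $W_\lam=U_\lam\oplus K_\lam$. Applying the automorphism, we obtain a projection $Q:W_\gam\to U_\gam$ which commutes with $M$. Then $VQH$ is a projection of $E_\gam$ onto $N_\gam$ which commutes with $\phi$. So $N_\gam$ has an invariant complement in $E_\gam$, and $\phi$ is Perron.

Next take $r=\tau(\phi)$. An eigenvalue $\gam$ of $\phi$ with $|\gam|>r$ has a conjugate $\lam$ with $|\lam|\le r$ and $\dim E_\lam\ge\dim E_\gam$. Then
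$$
\dim N_\gam=\dim U_\gam=\dim U_\lam\ge\dim N_\lam=\dim E_\lam\ge\dim E_\gam.
$$
Hence $N=E$ and $U=W$. Now (\ref{eq-iso}) says that $K_\gam=0$ for $|\gam|\ge\tau(\phi)$. \qed

\section{Construction of tilings}\label{sec-constr}

In this section we start from a non-singular integer $\ell\times\ell$ matrix $M$, and the tiling is to be found.

\subsection{Lattice substitutions.}
Consider a set $Y\subset\Z^\ell$ containing $0$, divided into finitely many {\em types}, with a finite-to-one {\em parent map} $\prt:Y\to Y$. We speak of children and descendants in the obvious sense. Let $Y^0$ be the set of points of the same type as $0$. We call $Y$ a {\em lattice substitution} for $M$ if
\begin{itemize}
\item[(S1)] for $y,y'$ of the same type, translation by $M(y'-y)$ maps the children of $y$ onto the children of $y'$ and preserves their types;
\item[(S2)] $\prt(0)=0$, and every point is a descendant of $0$;
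\item[(S3)] $Y^0$ spans $\R^\ell$, and $Y$ lies within a bounded distance of $Y^0$.
\end{itemize}

\begin{lemma}\label{lem-tiles}
Let $Y$ be a lattice substitution, $\phi$ an expanding map, and $V:\R^\ell\to\R^d$ a linear map with $VM=\phi V$. Suppose that $VY$ is relatively dense and that $|y-y'|\le{\rm const}\cdot|Vy-Vy'|$ on $Y$. Then there is a self-affine tiling with expansion $\phi$ whose return vectors span $V\Q^\ell$ over $\Q$.
\end{lemma}

{\em Proof.}
Discard the points which have no descendant in $Y^0$. This removes whole types and preserves all the hypotheses. Since $0$ is its own child, every remaining point has descendants of all remaining types in every sufficiently late generation.

Let $A(y)$ be the set of limits of $\phi^{-n}Vy_n$ over all sequences with $y_0=y$ and $\prt(y_{n+1})=y_n$. The vectors $y_{n+1}-My_n$ come from a finite set. So the limits exist, and $A(y)$ is a non-empty compact subset of $B_C(Vy)$ for a constant $C$. The set $A(y)-Vy$ depends only on the type of $y$, and
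\begin{equation}\label{eq-sub}
\phi A(y)=\bigcup_{\prt(y')=y}A(y').
\end{equation}
The union of all the $A(y)$ is closed, relatively dense and invariant under $\phi^{-1}$, so it is $\R^d$. By Baire's theorem some $A(y)$ has interior. By (\ref{eq-sub}) they all do, and iterating (\ref{eq-sub}) shows that each is the closure of its interior.

Suppose that $A(y)$ and $A(y')$ have a common interior point. Then there are $n$ and $w\in Y^0$ with $\prt^n(w)=y$ and $\phi^{-n}A(w)\subset A(y')$. Choose $v\in Y$ for which the set $Q(v)=\{v'\in Y:\ |Vv'-Vv|\le2C\}$ has the largest cardinality, and choose $k$ with $\prt^kQ(v)=\{0\}$. By (S1), $Q(v)+M^kw\subset\prt^{-k}(w)$. By maximality, this translate is all of $Q(w')$, where $w'=v+M^kw$. Since $A(w')\subset\phi^{k+n}A(y')$, the set $A(w')$ meets $A(v')$ for some $v'$ with $\prt^{k+n}(v')=y'$. But then $v'\in Q(w')$, so $\prt^{k+n}(v')=y$. Hence $y=y'$.

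Thus the sets $A(y)$, labeled by types, form a tiling fixed by the primitive tile-substitution (\ref{eq-sub}). It has FLC, because a bound on $|Vy-Vy'|$ leaves finitely many choices for $y-y'$. By (S2) each of its patches lies in $\phi^nA(0)$ for some $n$, and so recurs at all the points of $\phi^nVY^0$. Hence the tiling is repetitive. Finally, $VY^0\subset\Xi\subset V\Z^\ell$. \qed

\subsection{Dominated splittings.}
An $M$-invariant splitting $\R^\ell=E\oplus K$ is {\em dominated} if $E\ne0$, the map $\phi=M|_E$ is expanding, and every eigenvalue on $K$ has smaller modulus than every eigenvalue on $E$. We write $y=y_E+y_K$, and say that $y$ lies {\em over} $A\subset E$ if $y_E\in A$.

\begin{prop}\label{prop-constr}
For every dominated splitting there is a lattice substitution $Y$ which lies on the graph of a Lipschitz map $E\to K$, and whose projection $Y_E$ is relatively dense in $E$.
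\end{prop}

The idea is that $M$ reduces the slope of a Lipschitz graph, and the gain pays for refilling the graph with lattice points by a local rule. Points which survive for long enough are surrounded by a standard pattern. This forces the rule itself, and not merely a power of it, to have a repetitive fixed point.

\medskip

{\em Proof. Step 1: constants.}
Choose an inner product with $E\perp K$,
$$
\beta=\|\phi^{-1}\|<1\quad\mbox{and}\quad\kappa=\beta\,\|M|_K\|<1.
$$
Fix $\eps>0$ with $\kappa+6\eps\le1$ and $\beta\le1-2\eps$. Rescale the norm so that $2\Z^\ell$ is $\eps$-dense in $\R^\ell$. All balls below are in $E$. Put $r_0=3\|\phi\|$. Choose a smooth probability density $\psi$ on $E$, supported in a large ball $B_S$, with $r_0\int|\nabla\psi|\le\eps$. Let $\{d_1,\dots,d_k\}$ be a $1$-dense subset of $B_{r_0+1}$, and put $R_0=2S+r_0+k+2$. Choose $R_1$, and then $R_2$, so that
$$
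R_1\ge\frac{3}{1-\beta},\qquad(R_1-1)(\beta^{-1}-1)\ge R_0+1,
$$
$$
R_2\ge R_1e^{1/\eps},\qquad\beta^{-1}R_2>R_3:=R_2+\ell+1.
$$
Let $P_0$ be a maximal $1$-separated subset of $B_{R_1}$ containing $0$. Choose $x_1,\dots,x_\ell\in E$ with $|x_i|=R_2+i$, and put $P=P_0\cup\{x_1,\dots,x_\ell\}$. The integer $n_0$ is chosen last, large in terms of all these constants.

A {\em configuration} is a set $Y\subset\Z^\ell$, with an {\em age} in $\{0,\dots,n_0\}$ attached to each point, such that
\begin{itemize}
\item[(C1)] $|y_K-y'_K|\le|y_E-y'_E|$ for all $y,y'\in Y$;
\item[(C2)] $Y_E$ is $3$-dense in $E$;
\item[(C3)] $|y_E-y'_E|\ge\beta^{1-n}$ for distinct points whose ages are at least $n$.
\end{itemize}
Points of age $n_0$ are called {\em old}, and $Z$ denotes the set of old points. There is a configuration in which $0$ is old: round a maximal $1$-separated subset of $E$ containing $0$ to the lattice, and give all the other points age $0$.

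\medskip

{\em Step 2: the rule.}
Given a configuration $Y$, we define a new one, $\Phi Y$. Put $Y'=MY$ and $Z'=MZ$. Then $Y'$ is the graph of a $\kappa$-Lipschitz function on $Y'_E$. The set $Y'_E$ is $1$-separated and $r_0$-dense, and $Z'_E$ is $\beta^{-n_0}$-separated.

{\em Interpolation.} Let $Q\subset\Z^\ell$ be a non-empty finite graph of a $\kappa$-Lipschitz function. By Kirszbraun's theorem this function has a $\kappa$-Lipschitz extension $w_Q:E\to K$. Fix these extensions once and for all, compatibly with translations by $\Z^\ell$. Let $Q(c)$ be the part of $Y'$ over $B_{S+r_0}(c)$, and set
$$
u(x)=\int_E\psi(x-c)\,w_{Q(c)}(x)\,dc.
$$
The graph of $u$ contains $Y'$. Given $x$, take $y\in Y'$ with $|y_E-x|\le r_0$. For $c\in B_S(x)$ we have $y\in Q(c)$, so $|w_{Q(c)}(x)-y_K|\le r_0$. Since $\int\nabla\psi=0$, for almost every $x$
$$
Du(x)=\int\psi(x-c)\,Dw_{Q(c)}(x)\,dc+\int(w_{Q(c)}(x)-y_K)\otimes\nabla\psi(x-c)\,dc.
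$$
So $u$ is $(\kappa+\eps)$-Lipschitz.

{\em Flattening.} Let $\chi(t)=\min\{1,\eps\log^+(t/R_1)\}$. For $z\in Z'$ and $x\in B_{R_2}(z_E)$ put
$$
u'(x)=z_K+\chi(|x-z_E|)\,(u(x)-z_K),
$$
and put $u'=u$ outside these disjoint balls. Since $t\chi'(t)\le\eps$ and $|u(x)-z_K|\le|x-z_E|$, the function $u'$ is $(\kappa+2\eps)$-Lipschitz.

{\em Filling.} Let $\Lambda_0$ consist of $Z'_E+P$ and of the points of $Y'_E$ at distance at least $1$ from $Z'_E+P$. For $i=1,\dots,k$ put
$$
\Lambda_i=\Lambda_{i-1}\cup\{x\in\Lambda_0+d_i:\ \dist(x,\Lambda_{i-1})\ge1\}.
$$
The set $\Lambda_0$ is $1$-separated and $(r_0+1)$-dense. Hence $\Lambda_k$ is $1$-separated and $2$-dense.

{\em Rounding.} Replace each $x\in\Lambda_k$ by the point of $\Z^\ell$ nearest to $x+u'(x)$. There is one exception: if $x=z_E+x_i$ with $z\in Z'$, use the nearest point of $z+e_i+2\Z^\ell$, where $e_i$ is the $i$-th standard basis vector. Break ties by the lexicographic order. The resulting set is $\Phi Y$.

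{\em Ages.} The set $\Phi Y$ contains $Z'$, and these points remain old. If $y\in Y$ and
\begin{equation}\label{eq-survive}
\dist(\phi y_E,Z'_E)>R_3,
\end{equation}
then $My\in\Phi Y$, and its age is that of $y$ plus $1$. All other points get age $0$.

We check that $\Phi Y$ is a configuration. Rounding moves points by at most $\eps$, which gives (C2). Two points of $\Lambda_k$ at distance $t\ge1$ produce lattice points with
$$
|y_K-y'_K|\le(\kappa+4\eps)t\le(1-2\eps)t\le|y_E-y'_E|.
$$
This gives (C1), and (C3) for $n=0$. For $n\ge1$, the points of age at least $n$ are images under $M$ of points of age at least $n-1$, so (C3) is inherited.

By construction $\Phi(Y+v)=\Phi Y+Mv$ for $v\in\Z^\ell$. The choice of $R_0$ also gives the following locality property, in which ages are included.
\begin{itemize}
\item[(L)] The part of $\Phi Y$ over $B_\rho$ is determined by the part of $MY$ over $B_{\rho+R_0}$ and the part of $MZ$ over $B_{\rho+R_0+R_3}$.
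\end{itemize}

\medskip

{\em Step 3: the fixed point.}
Consider two configurations in which $0$ is old. Their images under $\Phi$ agree over $B_{R_1-1}$, since for both of them $\Lambda_k\cap B_{R_1}=P_0$ and $u'=0$ on $B_{R_1}$.

Suppose that the two configurations agree over $B_\rho$, with $\rho\ge R_1-1$. We claim that their images under $\Phi$ agree over $B_{\rho+1}$. Their images under $M$ agree over $B_{\rho/\beta}\supset B_{\rho+1+R_0}$. If $\rho/\beta\ge\rho+1+R_0+R_3$, the claim follows from (L). Otherwise $\rho$ is bounded independently of $n_0$. Then $0$ is the only point of $MZ$ over $B_{\rho+1+R_0+R_3}$, in both configurations, and (L) applies again.

It follows that the images under $\Phi^n$ agree over $B_n$ for $n\ge1$. So the iterates of a configuration in which $0$ is old stabilize over every ball. From now on $Y$ denotes their limit. It is a configuration, and $\Phi Y=Y$ by (L). Since $Y-M^nz=\Phi^n(Y-z)$,
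\begin{equation}\label{eq-rep}
Y-M^nz\ \mbox{and}\ Y\ \mbox{agree over}\ B_n\quad\mbox{for all}\ z\in Z,\ n\ge1.
\end{equation}

\medskip

{\em Step 4: $Z_E$ is relatively dense and $Z$ spans $\R^\ell$.}
Follow the orbit $y,My,\dots$ of a point $y\in Y$. Condition (\ref{eq-survive}) fails for old points, so it can hold at most $n_0$ times in a row. Since $MZ\subset Z$, the point $\phi^{n_0+1}y_E$ is therefore within $\|\phi\|^{n_0}R_3$ of $Z_E$. This proves the first assertion.

The exceptional rounding at $z=0$ produces points $y_i\in Y$ of age $0$, with $y_i\equiv e_i\pmod2$ and $R_2\le|(y_i)_E|\le R_3$. They are linearly independent, since their determinant is odd. Suppose that $y=M^ny_i$ belongs to $Y$ and has age $n<n_0$. Then $|\phi y_E|\ge R_2/\beta>R_3$, and for $z\in Z\setminus\{0\}$, (C3) gives
$$
|\phi y_E-\phi z_E|\ge\max\{\beta^{-n},\ \beta^{-n_0}-\|\phi\|^{n+1}R_3\}.
$$
If $n_0$ is large, the right-hand side exceeds $R_3$ for every $n$. So (\ref{eq-survive}) holds, and by induction the points $M^{n_0}y_i$ are old.

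\medskip

{\em Step 5: parents and types.}
Let $y\in Y$. If $|y_E-\phi z_E|\le R_1$ for an old point $z$, which is then unique, put $\prt(y)=z$. Otherwise let $\prt(y)$ be the point of $Y$ whose projection is nearest to $\phi^{-1}y_E$, with ties broken lexicographically. In both cases $|y_E-\phi\prt(y)_E|\le\max\{R_1,r_0\}$.

We have $\prt(0)=0$, and $|\prt(y)_E|<|y_E|$ for $y\ne0$. In the first case this is clear if $z=0$, and otherwise $|y_E|\ge|z_E|/\beta-R_1>|z_E|$ because $n_0$ is large. In the second case $|y_E|>R_1$, so $|\prt(y)_E|\le\beta|y_E|+3<|y_E|$. Since $Y_E$ is uniformly discrete, (S2) follows.

Say that $y$ and $y'$ have the same type if $Y-y$ and $Y-y'$ agree over $B_R$. By (C1) there are finitely many types. By (L), the type of $y$ determines $Y-My=\Phi(Y-y)$ over the ball of radius $R/\beta-R_0-R_3$. If $R$ is large, it therefore determines the positions of the children of $y$ relative to $My$, and their types. This is (S1). By (\ref{eq-rep}), $M^nZ\subset Y^0$ for $n\ge R$, so Step 4 and (C1) give (S3). Finally, $Y$ lies on a Lipschitz graph by (C1) and Kirszbraun's theorem. \qed

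\subsection{Products and shears.}

\begin{cor}\label{cor-shear}
Let $M=\bigoplus_jM_j$, where each $M_j$ is a non-singular integer matrix with a dominated splitting $E_j\oplus K_j$. Put $E=\bigoplus E_j$ and $K=\bigoplus K_j$. Let $L:K\to E$ be any linear map commuting with $M$, and let $V_Ly=y_E+Ly_K$. Then there is a self-affine tiling of $E$ with expansion $M|_E$ whose return vectors span $V_L\Q^\ell$ over $\Q$.
\end{cor}

{\em Proof.}
The product $Y$ of the sets given by Proposition~\ref{prop-constr} is a lattice substitution for $M$. It lies on the graph of a Lipschitz map $g(x)=(g_j(x_j))_j$, where $g_j:E_j\to K_j$. For $y\in Y$ we have $V_Ly=h(y_E)$, with $h(x)=x+Lg(x)$.

Decompose $E$ according to the moduli of the eigenvalues. The component of $Lg(x)$ of modulus $\rho$ involves only those $j$ for which $K_j$ has an eigenvalue of modulus $\rho$. For these $j$, all eigenvalues on $E_j$ have modulus greater than $\rho$. So this component depends only on the components of $x$ of larger modulus. Solving for the components of $x$ from the top down, we see that $h$ is a bijection with a Lipschitz inverse. Hence Lemma~\ref{lem-tiles} applies. \qed

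\medskip

{\em Proof of Theorem~\ref{th-exist}.}
Necessity is contained in Theorem~\ref{th-rigid}. For the converse, let $q\in\Z[t]$ be monic and irreducible, let $s\ge1$, and let $r>1$ be the modulus of a root of $q$. The companion matrix of $q^s$ has a dominated splitting in which $E$ corresponds to the roots of modulus at least $r$. Call its restriction to $E$ an {\em elementary map with threshold $r$}.

Let $\phi$ be Perron. For fixed $q$ and $s$, the number of Jordan blocks of size $s$ at a root $\gam$ of $q$ is a non-decreasing function of $|\gam|$. It is therefore a sum of indicator functions of sets $\{|\gam|\ge r\}$. So $\phi$ is linearly conjugate to a direct sum of elementary maps, and Corollary~\ref{cor-shear} with $L=0$ provides the tiling. \qed

\medskip

Note that $\tau(\phi)$ is the largest threshold in this decomposition. Indeed, among the roots of $q$, the multiplicity is maximal exactly at those which belong to all the summands associated with $q$.

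\section{Pisot substitutions}

For a self-affine tiling we use the notation $W,V,M,K$ of (\ref{eq-VM}). Let $W=W^+\oplus W^-$ be the invariant splitting for the eigenvalues of modulus at least $1$ and less than $1$. Since $\phi$ is expanding, $VW^-=0$. Put $K^+=K\cap W^+$. We regard row vectors as linear functionals on $W$.

\begin{lemma}\label{lem-crit}
A self-affine tiling fails to be weak-mixing if and only if some non-zero rational row vector vanishes on $K^+$. Its eigenvalues are relatively dense if and only if $K^+=0$.
\end{lemma}

{\em Proof.}
Say that $\alpha\in\R^d$ is paired with a rational row vector $\xi$ if $\langle Vw,\alpha\rangle=\xi w$ for all $w\in W^+$. In that case $\xi$ vanishes on $K^+$, and $\xi\ne0$ if $\alpha\ne0$.

Let $\alpha$ be an eigenvalue. By (\ref{eq-sum}), $\alpha^TVM^n=k_n+o(1)$ with integer row vectors $k_n$. So $k_{n+1}=k_nM$ for large $n$, that is, $k_n=\xi M^n$ with $\xi$ rational. Then $(\alpha^TV-\xi)M^n\to0$, which means that $\alpha$ is paired with $\xi$.

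Conversely, an integer vector $\xi\ne0$ which vanishes on $K^+$ is paired with a unique $\alpha$. We have $\alpha\ne0$, for otherwise the non-zero integer vectors $\xi M^n$ would tend to zero. For $z\in\Xi$, the difference $\langle\phi^nz,\alpha\rangle-\xi M^na(z)$ is exponentially small. By Theorem~\ref{th-main}, $(\phi^T)^k\alpha$ is an eigenvalue for large $k$. This proves the first statement.

If $K^+=0$, the vectors $\alpha$ obtained in this way span $\R^d$. So the group of eigenvalues spans $\R^d$ and is relatively dense. If $K^+\ne0$, consider the common kernel of the rational vectors vanishing on $K^+$. It is a non-zero rational $M$-invariant subspace. Take a rational vector $w\ne0$ in it. The $W^+$-component of $w$ also belongs to it, so every eigenvalue is orthogonal to $Vw\ne0$. \qed

\medskip

The next lemma says that a generic shear destroys all eigenvalues except those coming from stable polynomials.

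\begin{lemma}\label{lem-generic}
Every Perron map $\phi$ is the expansion of a self-affine tiling with the following property. If $p\in\Z[t]$ is monic and irreducible, and a non-zero rational row vector $\xi$ satisfies $\xi p(M)=0$ and $\xi K^+=0$, then $p$ is stable.
\end{lemma}

{\em Proof.}
Write $\phi$ as a sum of elementary maps, coming from matrices $M_j$ with splittings $E_j\oplus K_j$. Let the first have threshold $\tau(\phi)$. For each $\phi$-Pisot polynomial $p$ which violates (a) in Definition~\ref{def-stable}, add the companion matrix of $p^{s(p)}$ to $M_1$ as a direct summand, and add its space to $K_1$. The splitting remains dominated. Let $\wh M$ be the direct sum of all the matrices, acting on $\wh W=E\oplus\wh K$. Let $\wh K^+$ be the part of $\wh K$ for the eigenvalues of modulus at least $1$. We claim:
\begin{itemize}
\item[($*$)] every $\phi$-Pisot polynomial $p$ which is not stable has a root $\gam$, with $|\gam|>1$, such that $\wh K_\gam$ has a Jordan block of size $s(p)$.
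\end{itemize}
If (a) fails, this holds by construction. If (b) fails, it holds because $\wh M$ has the same number of blocks of size $s(p)$ at all roots of $p$ outside the unit circle, whereas $\wh M|_E$ does not.

Let $p$ be monic, irreducible and not stable, and let $\xi\ne0$ be a rational row vector with $\xi p(\wh M)=0$. Among the linear maps $L:\wh K\to E$ commuting with $\wh M$, consider the affine subspace defined by
\begin{equation}\label{eq-bad}
\xi(w-Lw)=0\quad\mbox{for all}\ w\in\wh K^+.
\end{equation}
We show that it is proper. If not, $\xi$ vanishes on $\wh K^+$ and on $L\wh K^+$ for every $L$. Now $\xi$ is non-zero on $\wh W_\gam$ for some root $\gam$ of $p$, and hence, being rational, for every root. So $\xi$ is non-zero on $E_\gam$ for every root with $|\gam|\ge1$. Such roots exist because $\wh M$ is non-singular. Thus $p$ is $\phi$-Pisot.

Take $\gam$ as in ($*$). Every $v\in E_\gam$ is annihilated by $(\phi-\gam)^{s(p)}$. So $v$ is the image of a generator of the block in ($*$) under a complex linear map $\wh K\otimes\C\to E\otimes\C$ commuting with $\wh M$. The real and imaginary parts of this map are admissible choices of $L$, so $\xi v=0$. Hence $\xi$ vanishes on $E_\gam$, a contradiction.

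There are countably many pairs $(p,\xi)$, so some $L$ violates (\ref{eq-bad}) for all of them. Take the tiling that Corollary~\ref{cor-shear} provides for this $L$, with its own data $W,V,M,K$. There is a rational surjection $J:\wh W\to W$ with $VJ=V_L$ and $J\wh M=MJ$. It maps $w-Lw$ into $K^+$ for every $w\in\wh K^+$. If $\xi$ is as in the statement, then $\xi J\ne0$ satisfies $\xi Jp(\wh M)=0$ and (\ref{eq-bad}). So $p$ is stable. \qed

\medskip

{\em Proof of Theorem~\ref{th-Pisot}}(ii).
Suppose that $p$ is stable, put $s=s(p)$, and consider any self-affine tiling with expansion $\phi$. Let $\lam$ be a root of $p$ with $|\lam|\ge\tau(\phi)$. By Theorem~\ref{th-rigid}, $V:W_\lam\to E_\lam$ is an isomorphism. Since $M$ is rational, its block sizes at every root of $p$ are those of $\phi$ at $\lam$. By (b), the largest of these sizes is $s$.

For a root $\gam$ with $|\gam|>1$, the map $V$ sends $p(M)^{s-1}W_\gam$ onto $p(\phi)^{s-1}E_\gam$. By (b) these spaces have the same dimension. So the map is injective, and $p(M)^{s-1}K_\gam=0$. Recall that $p$ has no root of modulus $1$. Let $q$ be the minimal polynomial of $M$ divided by $p$. Then $q(M)$ is a non-zero rational matrix which vanishes on $K^+$. By Lemma~\ref{lem-crit}, the tiling is not weak-mixing.

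Now suppose that no polynomial is stable, and take the tiling of Lemma~\ref{lem-generic}. The rational row vectors vanishing on $K^+$ form an $M$-invariant space. If it were non-zero, it would contain some $\xi\ne0$ with $\xi p(M)=0$ and $p$ irreducible. This is excluded, so the tiling is weak-mixing. \qed

\medskip

{\em Proof of Theorem~\ref{th-Pisot}}(i).
If $\alpha\ne0$ is an eigenvalue, choose $z\in\Xi$ with $\langle z,\alpha\rangle\ne0$. Lemmas \ref{lem-mart} and \ref{lem-Pisot} give a $\phi$-Pisot polynomial. (This implication does not need FLC.)

Conversely, let $p$ be $\phi$-Pisot. Among its roots outside the unit circle take one of least modulus. It is an eigenvalue of some elementary summand $\phi_1$ of $\phi$, and $p$ is stable for $\phi_1$. Take a self-affine tiling for each elementary summand and form their direct product. This is a self-affine tiling with expansion $\phi$. The factor corresponding to $\phi_1$ has a non-constant eigenfunction by part (ii), and hence so does the product. \qed

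\medskip

{\em Proof of Theorem~\ref{th-Meyer}.}
Suppose that some tiling with expansion $\phi$ has relatively dense eigenvalues. By Lemma~\ref{lem-crit}, $\phi$ is conjugate to $M|_{W^+}$. Since $M$ is an integer matrix, $\phi$ is of Pisot type.

Suppose next that $\phi$ satisfies the condition in (ii), and take any tiling with expansion $\phi$. A rational polynomial which annihilates $\phi$ also annihilates $M$, because $V$ is injective on $\Q^\ell$. So every eigenvalue $\gam$ of $M$ is conjugate to an eigenvalue $\lam$ of $\phi$, which we may take with $|\lam|\ge\tau(\phi)$. If $|\gam|\ge1$, Theorem~\ref{th-rigid} gives
$$
\dim W_\gam=\dim W_\lam=\dim E_\lam=\dim E_\gam.
$$
Hence $K^+=0$, and the eigenvalues are relatively dense.

If $\phi$ is of Pisot type, then each of its elementary summands satisfies the condition in (ii). So a direct product of tilings for the summands has relatively dense eigenvalues. This completes the proof of (i).

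Finally, suppose that the minimal polynomial $p$ of some eigenvalue of $\phi$ has no root of modulus at least $\tau(\phi)$. Then $p$ is not stable. For the tiling of Lemma~\ref{lem-generic}, the rational matrix $p(M)$ is singular, so $\xi p(M)=0$ for some rational $\xi\ne0$. By that lemma $\xi K^+\ne0$. Hence $K^+\ne0$, and the eigenvalues of this tiling are not relatively dense. \qed

\end{document}
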